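# Freeze-Tag in General Metrics: O(log log n) in Polynomial Time and O(1) in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Freeze-Tag Problem, one awake robot must wake $n$ sleeping robots as quickly as possible, and every awakened robot can help. Since 2003, the best approximation ratio known for general metrics, and even for tree metrics, has been $O(\sqrt{\log n})$. For every integer $s\ge1$ we give a deterministic $O(s)$-approximation for arbitrary metrics that runs in time $n^{O((\log n)^{1/s})}$. This gives ratio $O(\log\log n)$ in polynomial time and a constant ratio in quasi-polynomial time. For tree metrics we obtain a constant ratio in polynomial time.

## 1. Introduction

An instance of Freeze-Tag consists of an awake robot $o$, a set $V$ of $n$ sleeping robots, and a metric $d$ on their positions. Positions may coincide. Awake robots move at unit speed and wake a sleeping robot by visiting it. The goal is to minimize the *makespan*, the time at which the last robot wakes. We write $\mathrm{OPT}$ for the optimum.

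### Previous results

Arkin, Bender, Fekete, Mitchell and Skutella [1] introduced the problem. They gave an $O(\log n)$-approximation and proved that beating the ratio $5/3$ is NP-hard. Könemann, Levin and Sinha [3] improved the ratio to $O(\sqrt{\log n})$ in 2003. To my knowledge this has remained the best bound, even for weighted trees; see [1, Table 1] and [4].

Better ratios were known in special cases:

- a PTAS in fixed-dimensional $\ell_p$ spaces [1];
- a constant for stars [1], and for unweighted graphs with one robot per vertex [2];
- $2^{O(\sqrt{\log\log n})}$ for ultrametrics [1, conference version].

Recent work bounds the makespan by a constant times the radius of the instance in low-dimensional normed spaces. Bonichon, Casteigts, Gavoille and Hanusse [4] found the optimal constant $5$ for the $\ell_1$ plane. For the Euclidean plane the best constant known is $4.31$ [5, 6]. No such bound holds in general metrics, since the uniform metric needs $\Theta(\log n)$ times its radius. An algorithm for general metrics has to compete with the optimal schedule itself.

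### New results

**Theorem 1.** *For every integer $s\ge1$, Freeze-Tag in arbitrary metrics has a deterministic $O(s)$-approximation running in time $n^{O((\log n)^{1/s})}$. The hidden constants are absolute. In particular, there are:*

1. *an $O(\log\log n)$-approximation in polynomial time;*
2. *for every $\varepsilon\in(0,1]$, an $O(1/\varepsilon)$-approximation in time $2^{O(\log^{1+\varepsilon}n)}$.*

Thus there is a constant factor within which approximating Freeze-Tag is not NP-hard, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(n^{O(\log n)})$.

**Theorem 2.** *Freeze-Tag in tree metrics, including ultrametrics, has a deterministic polynomial-time $O(1)$-approximation.*

The results extend to the network design problem of [3], where the ratio $O(\sqrt{\log_B n})$ was obtained for a uniform degree bound $B$.

**Corollary 3.** *Theorems 1 and 2 also hold for the problem of finding a minimum-diameter spanning tree of a finite metric subject to arbitrary degree bounds $B_v\ge3$.*

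I do not obtain a constant ratio in polynomial time for general metrics; that question remains open. The constants below are large and have not been optimized.

### Overview

Section 3 shows that waking everyone reduces, at a constant-factor loss, to a much weaker task: if $k$ robots can be woken in time $t$, wake $k^{\Omega(1)}$ robots in comparable time. Section 4 uses this polynomial slack to assume that the unknown solution is a complete tree with one length bound per level. Section 5 finds a thinner tree in $s$ bottom-up stages. Each stage adds $O(t)$ to the depth, so the losses add rather than multiply. Section 6 treats tree metrics.

## 2. Preliminaries

Logarithms are base 2. Running times omit a factor polynomial in the input length.

A *wake-up tree* on $S\subseteq V$ is a rooted tree with vertex set $S$ in which each vertex has at most two children. Its *depth* is the largest total length of a path from the root. A robot arriving at the root can cause all of $S$ to be woken within that time. Deleting leaves gives wake-up trees of every smaller size, with the same root and no larger depth.

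Conversely, a schedule that starts from one robot and wakes $S$ in time $t$ gives a wake-up tree on $S$ of depth at most $t$. The children of $v$ are the next robots woken by $v$ and by the robot that woke $v$ [1]. Hence $\mathrm{OPT}$ is the minimum of $d(o,\text{root})+\text{depth}$ over wake-up trees on $V$. All distances are at most $2\,\mathrm{OPT}$.

**Lemma 4.** *Let $K\ge1$ be an integer. A wake-up tree with at least $K$ vertices can be partitioned into connected pieces, each having between $K$ and $3K$ vertices.*

*Proof.* While more than $3K$ vertices remain, take a lowest vertex whose subtree has at least $K$ vertices, and cut that subtree off. It has at most $2K-1$ vertices, so more than $K$ remain. ∎

Fix $a=320$.

**Definition.** An *$\alpha$-growth solver*, where $\alpha\ge1$, receives $U\subseteq V$ and an integer $g\ge1$ with $|U|\ge2^{ag}$. Let $t^*$ be the minimum depth of a wake-up tree on $2^{ag}$ robots of $U$. The solver returns a wake-up tree on $2^g$ robots of $U$ of depth at most $\alpha t^*$. Neither root is prescribed.

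## 3. Reduction to growth

**Theorem 5.** *Given an $\alpha$-growth solver, one can compute a schedule of makespan $O(\alpha)\,\mathrm{OPT}$ using polynomial time and polynomially many calls to the solver.*

We recruit teams of doubly exponentially increasing sizes and connect them by a minimum-cost flow. Set $K_0=1$ and $q_1=16$. For $p\ge1$, set
$$k_p=q_p^{2a},\qquad K_p=k_p^2,\qquad q_{p+1}=K_p^2=q_p^{8a}.$$
Let $P\ge0$ be the largest index with $K_P\le n$.

### Step 1: Teams

For $p=P,P-1,\dots,1$, do the following. Let $U$ be $V$ minus all robots in teams of rank greater than $p$. While $|U|\ge k_p$:

- Call the solver on $U$ with $2^g=q_p^2$. Call the returned tree a *territory*.
- Delete leaves until $q_p$ robots remain. The resulting tree is a *team of rank $p$*.
- Remove the whole territory from $U$.

Afterwards, each robot of $V$ that belongs to no team becomes a singleton team of rank $0$. The source $o$ is the only team of rank $P+1$.

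The teams are pairwise disjoint. For $1\le p\le P$, the territories of rank $p$ are disjoint, so

$$\text{the teams of rank } p \text{ contain at most } n/q_p \text{ robots in total.}\tag{1}$$

Write $\rho(H)$ and $\operatorname{dep}(H)$ for the root and depth of a team $H$.

### Step 2: A flow

Form a network with an arc from every team $H$ of rank $p$ to every team $G$ of rank $p+1$. Its cost is
$$c(H,G)=\operatorname{dep}(H)+d(\rho(H),\rho(G)).$$
Teams of rank $0$ have vertex capacity $1$. Teams of rank $1\le p\le P$ have vertex capacity $q_{p+1}$. The capacity of $o$ is unbounded.

**Lemma 6.** *There are $\lceil n/2\rceil$ paths from rank $0$ to $o$ that together respect the capacities, each of cost at most $6\alpha\,\mathrm{OPT}$.*

*Proof.* Fix an optimal wake-up tree on $V$, and let $f(v)\le\mathrm{OPT}$ be the time at which it wakes $v$. Apply Lemma 4 successively for $p=P,\dots,1$. This gives nested partitions into connected *$p$-pieces* with sizes in $[K_p,3K_p]$. The $0$-pieces are singletons. The *top* of a piece is its vertex nearest the root in the tree.

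For a $p$-piece $Q$ with $p\ge1$, its *seed* consists of its $k_p$ robots with smallest $f$, with ties broken in favor of ancestors. The seed is a wake-up tree rooted at $\operatorname{top}(Q)$. Let $\delta(Q)$ be its depth. Every $x\in Q$ outside the seed satisfies
$$f(x)\ge f(\operatorname{top}(Q))+\delta(Q).\tag{2}$$

For $v\in V$, let $Q_p(v)$ be the $p$-piece containing $v$, and let $x_p(v)$ be its top. Call $v$ *regular* if, for every $1\le p\le P$:

1. $v$ is in no team of rank $p$;
2. $Q_p(v)$ meets no team of rank greater than $p$;
3. $x_{p-1}(v)$ is not in the seed of $Q_p(v)$.

For a fixed $p$, each condition fails for at most $n/q_p$ robots.

- For the first condition, this is (1).
- For the second, teams of rank greater than $p$ contain at most $2n/q_{p+1}$ robots of $V$. The $p$-pieces they meet contain at most $6nK_p/q_{p+1}=6n/K_p\le n/q_p$ robots.
- For the third, the seeds of the $p$-pieces contain at most $nk_p/K_p=n/k_p$ robots. Each is the top of at most one $(p-1)$-piece, whose size is at most $3K_{p-1}\le q_p$. This accounts for at most $nq_p/k_p\le n/q_p$ robots.

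So at most $3\sum_p n/q_p\le 6n/16$ robots are irregular.

Let $v$ be regular, and let $Q=Q_p(v)$ with $p\ge1$. By the second condition, the seed of $Q$ lies in $U$ when the loop for rank $p$ starts. Fewer than $k_p$ robots remain when it ends, so some territory of rank $p$ meets the seed. Let $G(Q)$ be the team of the first such territory.

When that territory was computed, the whole seed was still in $U$. The territory therefore has depth at most $\alpha\delta(Q)$. Since it shares a robot with the seed,
$$\operatorname{dep}(G(Q))\le\alpha\delta(Q),\qquad d\bigl(\rho(G(Q)),\operatorname{top}(Q)\bigr)\le(\alpha+1)\delta(Q).\tag{3}$$

Route $v$ along
$$\{v\},\ G(Q_1(v)),\ \dots,\ G(Q_P(v)),\ o.$$
A territory of rank $p$ meets at most $q_p^2$ of the $p$-pieces. Its team thus carries at most $3K_pq_p^2\le q_{p+1}$ paths, as required.

It remains to bound the cost. Write $x_p=x_p(v)$ and $x_{P+1}=o$. These points lie in order on the optimal path from $o$ to $v$, so $\sum_{p=0}^{P} d(x_p,x_{p+1})\le\mathrm{OPT}$. By (2) and the third condition,
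$$\sum_{p=1}^P\delta(Q_p(v))\le\sum_{p=1}^P\bigl(f(x_{p-1})-f(x_p)\bigr)\le\mathrm{OPT}.$$
By (3), the route costs at most $\bigl(1+\alpha+2(\alpha+1)\bigr)\mathrm{OPT}\le6\alpha\,\mathrm{OPT}$. ∎

Compute an integral minimum-cost flow of value $\lceil n/2\rceil$. Decompose it into paths and keep the cheaper half, rounding up. At least $n/4$ paths remain, each of cost at most $12\alpha\,\mathrm{OPT}$.

In the union of these paths, take a shortest-path tree $\mathcal S$ rooted at $o$. Every team in $\mathcal S$ is at cost at most $12\alpha\,\mathrm{OPT}$ from $o$. A team of rank $p+1$ has at most $q_{p+2}$ children. For $p<P$ this follows from its capacity, and for $p=P$ it follows from $n<K_{P+1}$.

### Step 3: The schedule

A team may have far more children than robots, so we let siblings wake each other.

Put $q_0=2$ and $\beta=64a^2$. Then $q_{p+2}\le q_p^\beta$ for every $p\ge0$. For each team $G$ of rank $p+1$, sort its children $H$ in $\mathcal S$ by increasing $c(H,G)$. Place them, in that order, into a $q_p$-ary heap. The heap has at most $\beta+1$ levels.

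When a robot reaches $\rho(H)$, it starts the wake-up tree $H$. All $|H|+1$ robots involved then gather at $\rho(H)$. This takes time at most $2\operatorname{dep}(H)$, after which $H$ is *ready*.

A ready team sends one robot to each of its heap children, and one to the root of the heap formed by its own children in $\mathcal S$. It has enough robots. A team of rank $1\le p\le P$ has $q_p+1$ available, while a team of rank $0$ has two and has no children in $\mathcal S$. The source is ready at time $0$ and goes to the root of its children's heap.

Let $H$ be a child of $G$, and let $H_0,\dots,H_k=H$ be its path in the heap. By the triangle inequality through $\rho(G)$, the delay between $G$ and $H$ becoming ready is at most
$$\sum_{i=0}^k2c(H_i,G)\le2(\beta+1)\,c(H,G).$$
Summing along $\mathcal S$, all its teams are ready by time $24(\beta+1)\alpha\,\mathrm{OPT}$.

At least $n/4$ robots are now awake. Two further rounds, in each of which every awake robot wakes one sleeping robot, finish the schedule. Each round takes at most $2\,\mathrm{OPT}$. This proves Theorem 5. ∎

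## 4. Layered trees

Let $I$ be a finite nonempty set of integers, called *levels*. A *$b$-ary layered tree on $I$* is a complete $b$-ary tree whose generations are indexed by $I$ in increasing order. Its nodes are labelled by robots, and nodes on the same level have distinct labels. A robot may appear on several levels.

We identify a node with its *site*, the pair (level, robot). Distances between sites are distances between their robots. The tree *obeys* a sequence $(\ell_i)$ if every edge from a node on level $i$ to a child has length at most $\ell_i$.

**Lemma 7.** *From a binary layered tree with $k$ levels obeying $(L_i)$, one can compute a wake-up tree on at least $2^{k-1}$ of its labels, of depth at most $4\sum_iL_i$.*

*Proof.* Start with the root's robot awake and use one round for each non-final level. The round for level $i$ lasts $4L_i$. In it, each robot on that level makes a round trip to the positions of its two children, waking them if they are asleep. Labels on a level are distinct, so no robot has two assignments in a round. The last level has $2^{k-1}$ distinct labels. Convert this schedule to a wake-up tree. ∎

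The next lemma is a converse with polynomial slack. Its counting argument follows Pajor's proof of the Sauer–Shelah lemma, in the form used for trees by Pach, Solymosi and Tardos [7]. The numbers $y_i$ are needed only in Section 6.

**Lemma 8.** *Let $T$ be a wake-up tree with root $z$, at least $2^{ag}$ vertices, and depth at most $t$, where $t>0$. Put $h=2g$ and $u=t/(50g)$. There is a 16-ary layered tree on $\{0,\dots,h-1\}$, with labels in $T$, and there are numbers $\ell_i\ge0$ and $y_i$, such that:*

1. *the tree obeys $(\ell_i)$, and $\sum_i\ell_i\le3t$;*
2. *every label $x$ on level $i$ satisfies $|d(z,x)-y_i|\le u$.*

*Moreover, $(\ell,y)$ belongs to a list of $2^{O(g)}$ candidates computable from $g$ and $t$.*

*Proof.* We first show that every connected part of $T$ with at least $9^j$ vertices contains a complete binary tree of height $j$, on distinct vertices, in which each child is a descendant in $T$ of its parent. This is trivial for $j=0$. For $j\ge1$, use the top vertex as the root. Deleting it leaves a component with at least $(9^j-1)/2\ge4\cdot9^{j-1}$ vertices. Lemma 4 with $K=9^{j-1}$ splits that component into at least two pieces. Apply induction to two of them.

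Since $9^{100}\le2^{320}$, we obtain such a tree $B$ of height $M=100g$.

For $v\in B$, let $f_1(v)$ be the length of the path in $T$ from $z$ to $v$, and let $f_2(v)=f_1(v)+d(z,v)$. Both functions are nondecreasing down the tree, the second by the triangle inequality. Define the *stamp* $\sigma(v)=(\sigma_1(v),\sigma_2(v))$ by
$$\sigma_j(v)=(\text{generation of }v\text{ in }B)+\lfloor f_j(v)/u\rfloor,$$
where generations are numbered from $0$. Both coordinates strictly increase down $B$ and lie in $\{0,\dots,2M\}$. Also $\sigma_1\le3M/2$.

Consider complete binary trees on nodes of $B$ in which the two children of each node $x$ lie in the two different child subtrees of $x$ in $B$. If the stamp is constant on each generation of such a tree, call the sequence of stamps its *signature*. Let $\Sigma(v)$ be the set of signatures that occur within the subtree of $B$ rooted at $v$, including the empty sequence.

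A leaf has two signatures. If $v$ has children $v'$ and $v''$, then $\Sigma(v)$ contains $\Sigma(v')\cup\Sigma(v'')$. It also contains $\sigma(v)$ followed by any member of $\Sigma(v')\cap\Sigma(v'')$. These additional sequences are new, because stamps strictly increase. Hence
$$|\Sigma(v)|\ge|\Sigma(v')|+|\Sigma(v'')|,$$
and $B$ has at least $2^{M+1}$ signatures.

A signature is determined by its two coordinate sets. By the binary entropy bound, an $N$-element set has at most $2^{N/4}$ subsets of size at most $N/25$. Taking $N=2M+1$, at most $2^{M+1/2}$ signatures have length at most $N/25$. Some signature therefore has length greater than $N/25>8g$.

In a tree with this signature, keep generations $0,4,\dots,4(h-1)$. This gives a 16-ary layered tree. Let $(\sigma_1^i,\sigma_2^i)$ be the stamp of its level $i$. Set
$$\ell_i=u(\sigma_1^{i+1}-\sigma_1^i)\quad(i<h-1),\qquad\ell_{h-1}=0,\qquad y_i=u(\sigma_2^i-\sigma_1^i).$$

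If $w$ is a child of a node $v$ on level $i$, then $d(v,w)\le f_1(w)-f_1(v)\le\ell_i$, since the generation term pays for the rounding. Also $\sum_i\ell_i\le3uM/2=3t$. The second assertion follows from $d(z,x)=f_2(x)-f_1(x)$. Finally, $(\ell,y)$ is determined by two subsets of $\{0,\dots,2M\}$. ∎

**Guessing the parameters.** Both of our growth solvers begin in the same way. If $2^g$ robots of $U$ are co-located, return them. Otherwise $t^*>0$, and $t^*$ lies between the longest edge of an optimal tree and $n$ times that edge. So one of the values $2^id(x,x')$, with $x,x'\in U$ and $0\le i\le\lceil\log n\rceil$, is a number $t\in[t^*,2t^*]$.

Try all positive values of this form, all roots $z$, and all candidates $(\ell,y)$ from Lemma 8. There are polynomially many choices because $2^{ag}\le n$. Return the shallowest wake-up tree on $2^g$ robots found. It suffices to analyze the correct guess.

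## 5. Growth in general metrics

### 5.1 A search lemma

Consider a digraph on $N\ge2$ nodes with layers $X_1,\dots,X_k$, whose arcs go from each layer to the next. Each layer is partitioned into *classes* of size at most $\Lambda$.

A *$b$-tree* is a complete $b$-ary subtree of the digraph with its root in $X_1$ and its leaves in $X_k$. It is *rainbow* if its nodes lie in distinct classes. The following greedy recursion is in the spirit of the recursive greedy method for directed Steiner trees [8].

**Lemma 9.** *In time $N^{O(k)}$ one can either find a rainbow $b$-tree or correctly conclude that the digraph contains no $4\Lambda b$-tree.*

*Proof.* For a node $x$ and a union of classes $F$, define $\mathrm{Find}(x,F)$ as follows.

1. If $x\in F$, fail. Otherwise, if $x\in X_k$, return $x$.
2. Set $F'=F$ and scan the out-neighbors $y$ of $x$, calling $\mathrm{Find}(y,F')$ for each. After each success, attach the returned tree to $x$ and add the classes of its nodes to $F'$.
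3. Return as soon as there are $b$ successes. Fail if the scan ends first.

Every returned tree is rainbow and avoids $F$. We run $\mathrm{Find}(x,\emptyset)$ for all $x\in X_1$, which takes time $N^{O(k)}$.

Suppose that there is a $D$-tree $R$, where $D=4\Lambda b$. For $x\in R$, define
$$\Phi(x,F)=\sum_{i\ge0}(2/D)^i\,\bigl|\{y\in F: y\text{ lies } i\text{ generations below }x\text{ in }R\}\bigr|.$$
We prove by induction from the leaves that $\mathrm{Find}(x,F)$ succeeds whenever $\Phi(x,F)<1$. Applying this to the root with $F=\emptyset$ proves the lemma.

The hypothesis gives $x\notin F$, which settles the case of a leaf. Suppose the call fails at an internal node $x$, and let $F'$ be its final forbidden set. The set $F'\setminus F$ has no node in the layer of $x$, and at most $\Lambda b^i$ nodes in the layer $i$ steps below. Therefore
$$\Phi(x,F')\le\Phi(x,F)+\sum_{i\ge1}\Lambda(2\Lambda)^{-i}<2.$$

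Since $x\notin F'$, the value $\Phi(x,F')$ is twice the average of $\Phi(y,F')$ over the $D$ children $y$ of $x$ in $R$. So some child has $\Phi(y,F')<1$. When $y$ was scanned, the forbidden set was a subset of $F'$, so that call succeeded by induction. But then $y\in F'$, and $\Phi(y,F')\ge1$. This is a contradiction. ∎

Applying Lemma 9 to all $h$ levels at once already gives a constant ratio in time $n^{O(\log n)}$. To be faster, we apply it to few layers at a time, using previously built trees as the classes.

### 5.2 Building the tree in stages

**Proposition 10.** *Suppose that there is a 16-ary layered tree on $\{0,\dots,h-1\}$, with labels in $U$, obeying a given sequence $\ell$ with $\sum_i\ell_i\le\tau$, where $\tau>0$. Let $m=\max(4,\lceil h^{1/s}\rceil)$. In time $s(nh)^{O(m)}$ one can find a binary layered tree with labels in $U$ and more than $h/2$ levels, obeying a sequence $L$ with*
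$$\sum_iL_i\le(70s+1)\tau.$$

*Proof.* Write $\ell(I)=\sum_{i\in I}\ell_i$, and put $\lambda=2\tau/h$.

**Windows and good levels.** For $0\le j\le s$, divide $\{0,\dots,h-1\}$ into consecutive *$j$-windows* of $m^j$ levels. The last window may be shorter. These partitions are nested, and there is only one $s$-window.

A $j$-window $I$ is *slow* if $\ell(I)>\lambda m^j$. A level is *good* if it lies in no slow window, for any $j$. Let $\Gamma$ be the set of good levels. The maximal slow windows are disjoint, and each satisfies $|I|<\ell(I)/\lambda$. They cover fewer than $\tau/\lambda=h/2$ levels, so $|\Gamma|>h/2$.

Call a window *live* if it contains a good level. A live window is not slow.

For consecutive good levels $i<i'$, let $j(i)\in\{0,\dots,s-1\}$ be the largest $j$ for which they lie in different $j$-windows. Define
$$L_i=\ell(\{i+1,\dots,i'-1\})+35\lambda m^{j(i)}.$$
There are at most $h/m^j$ boundaries between $j$-windows. Hence
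$$\sum_iL_i\le\tau+\sum_{j=0}^{s-1}\frac h{m^j}\cdot35\lambda m^j=(70s+1)\tau.$$

**The invariant.** Let $I$ be a live window. A *witness for $I$* is a 16-ary layered tree on $I$ obeying $\ell$. A *gadget for $I$* is a binary layered tree on $\Gamma\cap I$ obeying $L$. All labels are in $U$.

For every live $j$-window $I$, we construct a family $\mathcal G_I$ of pairwise site-disjoint gadgets for $I$ such that:

- **(A)** each gadget has diameter at most $16\lambda m^j$ in the metric $d$;
- **(B)** every witness for $I$ shares a site with some gadget in $\mathcal G_I$.

The $s$-window has a witness by assumption. By (B), it then has a gadget, which proves the proposition.

For $j=0$ and $I=\{i\}$, take all single sites $(i,v)$ with $v\in U$.

**From $j$ to $j+1$.** Let $I$ be a live $(j+1)$-window, and put $r=m^j$. Let $J_1,\dots,J_k$ be the live $j$-windows inside $I$, in order, so $k\le m$. For $p<k$, let $Z_p$ be the set of levels strictly between $J_p$ and $J_{p+1}$, and put
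$$e_p=3\lambda r+\ell(Z_p).$$

Initially all gadgets of $\mathcal G_{J_1},\dots,\mathcal G_{J_k}$ are *unused*. Form a layered digraph as follows.

- Layer $X_p$ consists of the sites of the unused gadgets in $\mathcal G_{J_p}$.
- Each such gadget is one class. It has fewer than $2^r$ sites.
- There is an arc from $x\in X_p$ to $y\in X_{p+1}$ when $d(x,y)\le e_p$.

Apply Lemma 9 with $b=\Lambda=2^r$. If it returns a rainbow tree, prune it so that each node in layer $p<k$ has exactly $2^{|\Gamma\cap J_p|}$ children. Call the result the *skeleton*.

Replace each skeleton node by the gadget containing it. A gadget for $J_p$ has $2^{|\Gamma\cap J_p|-1}$ leaves. For $p<k$, attach to each leaf the roots of two child gadgets, using every child gadget once. Add the resulting tree to $\mathcal G_I$ and mark its constituent gadgets as used.

Repeat, with the updated digraph, until the search fails.

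**The results are disjoint gadgets.** The skeleton is rainbow, so the constituents in each layer are distinct and hence site-disjoint. Labels on each level are therefore distinct. By (A), a new edge leaving a gadget for $J_p$ has length at most
$$16\lambda r+e_p+16\lambda r=35\lambda r+\ell(Z_p)\le L_i,$$
where $i$ is the last good level of $J_p$. No constituent is used twice, so the new gadgets are pairwise site-disjoint.

**Proof of (A).** Since $I$ is not slow, $\sum_pe_p\le3\lambda rm+\ell(I)\le4\lambda rm$. The skeleton thus has diameter at most $8\lambda rm$. Every site of the new gadget is within $16\lambda r$ of a skeleton node. As $m\ge4$, the gadget has diameter at most
$$8\lambda rm+32\lambda r\le16\lambda rm.$$

**Proof of (B).** Suppose that, when the search fails, some witness $R$ for $I$ shares no site with any gadget of $\mathcal G_I$.

Let $w$ be a node of $R$ on the first level of $J_p$. Together with its descendants on the levels of $J_p$, it forms a witness for $J_p$. By induction, that witness contains a site $x(w)$ of a gadget in $\mathcal G_{J_p}$. This gadget is unused, because a used gadget lies entirely inside a member of $\mathcal G_I$. Thus $x(w)\in X_p$. Different nodes $w$ on this level have disjoint subtrees, so the sites $x(w)$ are distinct.

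Now let $p<k$, and let $w'$ be a descendant of $w$ on the first level of $J_{p+1}$. Travelling through $w$ gives
$$d(x(w),x(w'))\le2\ell(J_p)+\ell(Z_p)+\ell(J_{p+1})\le e_p.$$
So $x(w)\to x(w')$ is an arc. The window $J_p$ has its full length $r$, so $w$ has at least $16^r\ge4\cdot4^r=4\Lambda b$ such descendants. The digraph therefore contains a $4\Lambda b$-tree, contradicting the failure of the search.

**Running time.** There are at most $(s+1)h$ windows. Each family has at most $n$ gadgets, since their roots are distinct sites on one level. Each search involves at most $nh$ nodes and $m$ layers. ∎

### Proof of Theorem 1

We may assume $n\ge4$ and $s\le\lceil\log\log n\rceil$. For the correct guess in Section 4, apply Proposition 10 with $h=2g$ and $\tau=3t\le6t^*$. The resulting tree has at least $g+1$ levels. Lemma 7, followed by deleting leaves, gives a wake-up tree on $2^g$ robots of depth at most $24(70s+1)t^*$.

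Since $h\le\log n$, this is an $O(s)$-growth solver running in time $n^{O((\log n)^{1/s})}$. Theorem 5 completes the proof. The two special cases are $s=\lceil\log\log n\rceil$ and $s=\lceil1/\varepsilon\rceil$. ∎

## 6. Tree metrics: proof of Theorem 2

Take the correct guess of $t,z,\ell,y$ from Section 4, with $h=2g$ and $u=t/(50g)$. Root the host tree at the position of $z$, and define
$$(x|x')=\tfrac12\bigl(d(z,x)+d(z,x')-d(x,x')\bigr).$$
This is the distance from $z$ to the lowest common ancestor of $x$ and $x'$. Hence, for each $\theta$, the relation "$x=x'$ or $(x|x')\ge\theta$" is an equivalence relation. These relations become finer as $\theta$ increases.

For $i<h-1$, let $\sim_i$ be this relation for
$$\theta_i=\tfrac12(y_i+y_{i+1}-\ell_i)-u.$$
For each level $i$, put $A_i=\{x\in U:|d(z,x)-y_i|\le u\}$. For $x\in A_i$ and $x'\in A_{i+1}$, direct substitution gives
$$d(x,x')\le\ell_i\ \Longrightarrow\ x\sim_ix'\ \Longrightarrow\ d(x,x')\le\ell_i+4u.\tag{4}$$

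Call a binary layered tree on an interval of levels *admissible* if its labels on level $i$ lie in $A_i$ and are $\sim_i$-equivalent to the labels of their children. By Lemma 8 and (4), an admissible tree on $\{0,\dots,h-1\}$ exists. We find one by an exact recursion.

For an interval $I$ and $C\subseteq U$, let $N(I,C)$ be the maximum number of site-disjoint admissible trees on $I$ with labels in $C$. Clearly $N(\{i\},C)=|A_i\cap C|$.

If $|I|>1$, choose $j\in I\setminus\{\max I\}$ minimizing $\theta_j$. Split $I$ just after $j$ into $I_1$ and $I_2$. Then
$$N(I,C)=\sum_E\min\left\{N(I_1,E),\ \left\lfloor\frac{N(I_2,E)}{2^{|I_1|}}\right\rfloor\right\},\tag{5}$$
where $E$ ranges over the classes of $\sim_j$ within $C$.

To see this, note that $\sim_j$ is the coarsest relation used in $I$, so each admissible tree lies in a single class $E$. It consists of one admissible tree on $I_1$ and $2^{|I_1|}$ admissible trees on $I_2$. Conversely, any such site-disjoint trees in $E$ can be joined, because all pairs in $E$ are $\sim_j$-equivalent. Trees on $I_1$ never share sites with trees on $I_2$, so the two families can be chosen independently.

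The recursion uses fewer than $2h$ intervals. For each interval, the sets $C$ that occur are nonempty and disjoint. So (5) makes $O(nh)$ recursive calls, and it constructs the trees in polynomial time.

By (4), the resulting tree obeys bounds of total length at most $3t+4uh\le4t$. It has $2g\ge g+1$ levels. Lemma 7 gives a wake-up tree on $2^g$ robots of depth at most $16t\le32t^*$. This is a polynomial-time $32$-growth solver, and Theorem 5 completes the proof. ∎

## 7. Degree-bounded trees: proof of Corollary 3

For an $n$-point metric with $n\ge3$, we may assume $B_v\le n$. Place $B_v-2$ sleeping robots at each point $v$, and place the source at an arbitrary point $z$. There are at most $n^2$ robots.

Suppose a feasible spanning tree has diameter $\Delta$. Root it at a leaf and send the source there. When $v$ is reached, $B_v-1$ robots are available for its at most $B_v-1$ children. Thus $\mathrm{OPT}\le2\Delta$.

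Conversely, take a schedule of makespan $\mu$. Order its awakenings chronologically, breaking ties in causal order. Say that a robot *opens* $v\ne z$ if it performs the first awakening there. The source opens $z$ at time $0$.

If a robot opens $v\ne z$, define the parent of $v$ to be the last point that this robot opened earlier, or its home if there is none. The parent is opened before $v$, by at least their distance in time. So these edges form a spanning tree of depth at most $\mu$.

A point $v$ has at most one child for each robot that slept there, and at most one for the robot that opened it. Its degree is therefore at most $B_v$. The tree is feasible and has diameter at most $2\mu$. Hence an $\alpha$-approximation for Freeze-Tag gives a $4\alpha$-approximation for this problem. ∎
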